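\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Nm}{\mathrm N}

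\title{On the average rank of odd symmetric powers of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The odd symmetric powers of the Tate module of an elliptic curve $E$ govern the homologically trivial cycles on powers of $E$. We study their $3$-adic Bloch--Kato Selmer groups as $E$ runs over all elliptic curves over a number field, ordered by height. We prove that the average rank is bounded for the third, fifth and seventh symmetric powers, and for infinitely many others. Over a field containing $\cos(2\pi/3^k)$ we prove the same for every odd power less than $3^k$.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background.}
Let $K$ be a number field of degree $d$ with ring of integers $\cO$, and consider the family of elliptic curves
\begin{equation}\label{eq_family}
E_b : y^2=x^3+Ax+B,\qquad b=(A,B)\in\cO^2,\qquad \Delta(b)=4A^3+27B^2\neq0.
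\end{equation}
Let $\cF(X)$ be the set of such $b$ with $|A|\le X^4$ and $|B|\le X^6$ in every complex embedding, so that $\#\cF(X)\asymp X^{10d}$. For a non-negative function $f$ of $b$ we put
\[ \Avg f=\limsup_{X\to\infty}\frac1{\#\cF(X)}\sum_{b\in\cF(X)}f(b). \]
The Mordell--Weil ranks of elliptic curves are bounded on average. This follows, for example, from the next theorem, due to Bhargava and Shankar \cite{BS} for $K=\Q$ and to Bhargava, Shankar and Wang \cite{BSW} in general.

\begin{theorem}\label{thm_BS}
When elliptic curves over $K$ are ordered by height, the average size of the $3$-Selmer group is $4$.
\end{theorem}

For integers $n\ge1$ and $j$, let $W_{n,j}(E)=(\Sym^nV_3E)(j)$, where $V_3E=T_3E\otimes\Q_3$. If $n$ is odd, then $W_n(E)=W_{n,(1-n)/2}(E)$ is self-dual of weight $-1$. The dimension of its Selmer group $H^1_f(K,W_n(E))$ is conjecturally the order of vanishing of $L(\Sym^nE,s)$ at the central point \cite{BK}, and the group should be spanned by classes of algebraic cycles on $E^n$. These cycles and $L$-functions have been studied by Buhler, Schoen and Top \cite{BST} for $n=3$, and the $L$-functions for larger $n$ by Martin and Watkins \cite{MW} and Dummigan and Watkins \cite{DW}.

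One expects $\dim H^1_f(K,W_n(E_b))$ to be bounded on average for every odd $n$. To our knowledge this has not been proved for any $n>1$. The composition factors of $W_n(E)$ modulo $3$ are twists of $E[3]$, so Theorem \ref{thm_BS} does give some information. However, the resulting descent loses a constant at each prime of bad reduction, and it bounds the average over $\cF(X)$ only by $O(\log\log X)$.

\paragraph{The results of this paper.}
We remove this loss. Let $G_{K,b}$ be the Galois group of the maximal extension of $K$ unramified outside $6\Delta(b)\infty$. The Selmer group is a subspace of $H^1(G_{K,b},W_{n,j}(E_b))$, and we bound this larger space.

\begin{theorem}\label{thm_main}
Let $n\geq 1$ be odd and let $j\notin\{1,-n\}$ be an integer. Suppose that one of the following holds:
\begin{enumerate}
\item $n\le7$.
\item There is an integer $k\ge1$ such that $K$ contains $\cos(2\pi/3^k)$ and $3^{k+\ord_3(n+j)}>n$.
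\end{enumerate}
Then for every integer $r\ge1$ we have
\[ \Avg\,\big(\dim_{\Q_3}H^1(G_{K,b},W_{n,j}(E_b))\big)^r\le C(K,r)\,n^r, \]
where $C(K,r)$ depends only on $K$ and $r$.
\end{theorem}

The dependence on $n$ is optimal, because the global Euler characteristic formula shows that the dimension is at least $d(n+1)/2$. We may take $k=1$ for any field. So over $\Q$ the theorem applies to every odd $n$, for the twists $j$ in an arithmetic progression. At the central twist it gives the following.

\begin{corollary}\label{cor_selmer}
The average of $\dim H^1_f(K,W_n(E_b))$ is finite, as are all its higher moments, in each of the following cases:
\begin{enumerate}
\item $K$ is any number field, and $n\in\{3,5,7\}$ or $n=2\cdot3^s-1$ for some $s\ge0$.
\item $K$ contains $\cos(2\pi/3^k)$, and $n$ is any odd positive integer less than $3^k$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor_cycles}
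Suppose that $N\le8$, or that $N<3^k$ and $K$ contains $\cos(2\pi/3^k)$. Then for every $i$, the $\Q_3$-span of the image of the Abel--Jacobi map
\[ \mathrm{CH}^i(E_b^N)_{\hom}\to H^1\big(K,H^{2i-1}_{\text{\'et}}(E^N_{b,\overline K},\Q_3(i))\big) \]
has bounded average dimension.
\end{corollary}

The same statements hold for isomorphism classes of elliptic curves, ordered by the height of \cite{BSW}. Indeed, there are $\asymp X^{10d}$ classes of height at most $X^d$, and each has a model in $\cF(O(X))$ \cite[\S\S1, 2.2]{BSW}. We do not obtain all odd $n$ over $\Q$ at the central twist. The first case left open is $n=9$.

\paragraph{Methodology.}
A chain of Galois-stable lattices in $W_{n,j}(E)$ breaks its cohomology into Selmer groups for twists of $E[3]$. By the Greenberg--Wiles formula, such a group can be small only if its local conditions are, on the whole, no larger than the unramified ones. Their sizes are determined by the ratios of the Tamagawa factors of successive lattices, and for $n\ge3$ these factors can be non-trivial even at primes which divide $\Delta$ exactly once. In \S\ref{sec_chains} we construct chains along which the Tamagawa factors at all such primes are constant. For large $n$ the chain lies in a representation induced from an Iwahori subgroup.

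The local conditions that result have the right size, but they need not be the Kummer conditions, and they need not be isotropic. We prove that \emph{any} local conditions of this size, varying with $b$ in a uniformly locally constant way, give Selmer groups of bounded average dimension (Theorem \ref{thm_selmer}). The Selmer classes correspond to cubic curves in Severi--Brauer surfaces which vary with the class. Following \cite{BGW}, we regard them as orbits of inner forms of $\mathrm{PGL}_3$. We count these orbits by the averaging method of \cite{BS}, in an adelic form (compare \cite{Poo}). The count is uniform in the inner form because a non-split form is anisotropic, so that by the Hilbert--Mumford criterion the relevant lattices have no short vectors.

We can impose local conditions only to a modulus which is a small power of $X$, so we discard the large prime factors of $\Delta$ and sieve. This device goes back to Erd\H{o}s \cite{Erd}. It was applied to Selmer groups by Koymans, Pagano and Sofos \cite{KPS} and by Koymans and Smith \cite{KS}. The main theorem of \cite{KS} is the closest precedent for Theorem \ref{thm_selmer}. It treats general local conditions on a fixed Galois module, whereas here the module varies.

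\paragraph{Notation.}
If $\p$ is a prime of $K$, then $K_\p$, $\cO_\p$ and $\Nm\p$ denote the completion, its ring of integers and the norm. We give $\cO_\p$ volume $1$. We say that $\p$ is \emph{simple} for $b\in\cO_\p^2$ if $\p\nmid6$ and $\ord_\p\Delta(b)=1$. We put $b^*=(9A,-27B)$, so that $E_{b^*}[3]\cong E_b[3]\otimes\mu_3$. The letter $C$ denotes a positive constant which may change from line to line. Unless we say otherwise, $C$ and all implied constants depend only on $K$.

\section{Balanced chains of lattices}\label{sec_chains}

In this section we construct the lattices used in the descent, and compute the local conditions that they define.

\subsection{Definition of a balanced chain}

Let $\Gamma=\mathrm{GL}_2(\Z_3)$ act on $\Z_3x\oplus\Z_3y$. For $u\in\Z_3^\times$, define elements of $\Gamma$ by
\[ \sigma:(x,y)\mapsto(x+y,y),\qquad \varphi_u:(x,y)\mapsto(x,uy), \]
so that $\varphi_u\sigma\varphi_u^{-1}=\sigma^u$. Let $D$ be the group of the four maps $(x,y)\mapsto(\pm x,\pm y)$. We fix an odd $n$, and write $W_{n,j}$ for the space of forms of degree $n$ in $x,y$ over $\Q_3$, with the action of $\Gamma$ twisted by $\det^j$.

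Let $W$ be any continuous finite-dimensional $\Q_3$-representation of $\Gamma$ on which $-1$ acts as $-1$. A \emph{step} in $W$ is a pair $T\supset T'$ of $\Gamma$-stable lattices such that $T/T'$ is a simple $\Gamma$-module. The simple $\F_3[\Gamma]$-modules are the $\Sym^a\F_3^2\otimes\det^e$ with $0\le a\le2$ and $e\in\{0,1\}$. The action of $-1$ therefore forces
\begin{equation}\label{eq_simple}
T/T'\cong\F_3^2\otimes{\det}^e .
\end{equation}
For a $\Gamma$-stable lattice $T$, let $\overline T$ be its image in $W/(\sigma-1)W$, and put
\[ \widehat T=\{w\in W\mid(\sigma-1)w\in T\},\qquad \Phi(T)=\widehat T/(T+W^\sigma). \]
The group $\Phi(T)$ is finite, and the diagonal matrices act on it. It is the analogue of a N\'eron component group.

\begin{definition}
A step $T\supset T'$ is \emph{balanced} if the inclusions $T^\sigma\supset T'^\sigma$ and $\overline T\supset\overline{T'}$ are both equalities or are both strict. A \emph{$k$-balanced chain} is a sequence $T_0\supset T_1\supset\dots\supset T_m=3T_0$ of balanced steps such that $\varphi_u$ acts trivially on every $\Phi(T_i)$ whenever $u\equiv1\bmod3^k$.
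\end{definition}

By (\ref{eq_simple}), such a chain has length $m=\frac12\dim W$.

\begin{lemma}\label{lem_class}
If $T\supset T'$ is a balanced step, then $\Phi(T)$ and $\Phi(T')$ have the same class in the Grothendieck group of finite $\Z_3[D]$-modules.
\end{lemma}

\begin{proof}
Let $M=T/T'$, and let $M_1$ and $M_2$ be the images in $M$ of $T^\sigma$ and $T\cap(\sigma-1)W$. Then $M_1\subset M^\sigma=(\sigma-1)M\subset M_2$. Since the step is balanced, $(M_1,M_2)$ is either $(0,M)$ or $(M^\sigma,M^\sigma)$. We have
\[ [\Phi(T)]-[\Phi(T')]=[\widehat T/\widehat{T'}]-[M/M_1], \]
and $\sigma-1$ induces an isomorphism $\widehat T/\widehat{T'}\to M_2$ which commutes with $\sigma$.

In the first case, $\widehat T/\widehat{T'}$ and $M$ are both $2$-dimensional over $\F_3$, with $\sigma$ acting non-trivially. The element $\varphi_{-1}$ conjugates $\sigma$ to its inverse, so it acts on neither as a scalar. Hence each is the sum of the two characters of $D$ that are non-trivial on $-1$. In the second case, the natural map $M\to\widehat T/\widehat{T'}$ has kernel $M^\sigma$ and its target has order $3$, so $M/M_1\cong\widehat T/\widehat{T'}$.
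\end{proof}

\subsection{Small symmetric powers}

Let $\eta(w)$ denote the coefficient of $x^n$ in $w\in W_{n,j}$. Then $W_{n,j}^\sigma=\Q_3y^n$ and $(\sigma-1)W_{n,j}=\ker\eta$, and the same holds with $\sigma$ replaced by any positive power.

\begin{proposition}\label{prop_small}
If $n\le7$, then $W_{n,j}$ contains a $1$-balanced chain.
\end{proposition}

\begin{proof}
Let $T_0$ be the $\Z_3$-span of the forms $(ax+a'y)^n$ with $a,a'\in\Z_3$. Let $T_1$ be the sublattice of forms which induce the zero function $\F_3^2\to\F_3$. As $n$ is odd, $(ax+a'y)^n$ induces the same function as $ax+a'y$. So $T_0/T_1$ has dimension $2$, and $T_0\supset T_1$ is a step. We have $y^n\notin T_1$, $\eta(T_0)=\Z_3$ and $\eta(T_1)\subset3\Z_3$, so this step changes both $T^\sigma$ and $\overline T$. Continue by arbitrary steps from $T_1$ to $3T_0$. Each of $T^\sigma$ and $\overline T$ changes by index $3$ along the whole chain, so the later steps change neither. Thus every step is balanced.

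Let $P\supset T_0$ be the lattice of all forms with coefficients in $\Z_3$. We have $P^\sigma=T_0^\sigma$ and $\overline P=\overline{T_0}$, so any steps leading from $P$ to $T_0$ are balanced. Lemma \ref{lem_class} gives $[\Phi(T_i)]=[\Phi(P)]$ for all $i$.

The forms $p_i=x(x-y)\cdots(x-(i-1)y)y^{n-i}$, for $0\le i\le n$, are a basis of $P$, and $(\sigma-1)p_i=ip_{i-1}$. If we filter by the degree in $x$, the graded pieces of $\Phi(P)$ are therefore the groups $\Z_3/i\Z_3$ for $1\le i\le n$, with $D$ acting as it does on $x^iy^{n-i}$. Since $n\le7$, only $i=3$ and $i=6$ can contribute, and they give different characters of $D$. So each $D$-eigenspace of each $\Phi(T_i)$ has order at most $3$. The pro-$3$ group $\{\varphi_u\mid u\equiv1\bmod3\}$ preserves these eigenspaces, and hence acts trivially.
\end{proof}

\subsection{Lattices induced from an Iwahori subgroup}

Let $W^\sharp_{n,j}$ be the space of functions $l\mapsto w_l\in W_{n,j}$ on the set of four lines $l\subset\F_3x\oplus\F_3y$, with the action $(\gamma w)_{\gamma l}=\gamma w_l$. The constant functions form a direct summand isomorphic to $W_{n,j}$.

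Let $l_0=\langle y\rangle$ and $l_1=\langle x\rangle$. The element $\sigma$ fixes $l_0$ and permutes the other three lines cyclically. Let $I\subset\Gamma$ be the stabilizer of $l_0$. Then $I=DI^+$, where $I^+$ is the subgroup of elements which are unipotent modulo $3$. If $U\subset W_{n,j}$ is an $I$-stable lattice, we put $U(\gamma l_0)=\gamma U$ and $U^\sharp=\bigoplus_lU(l)$. This is a $\Gamma$-stable lattice in $W_{n,j}^\sharp$, and $U(l_1)$ is obtained from $U$ by exchanging $x$ and $y$.

For $s\in\Z$, let $U_s$ be the $\Z_3$-span of the elements $3^ax^iy^{n-i}$ with $a\in\Z$ and $2a+(n-i)\ge s$. Then $U_s$ is $I$-stable, $U_{s+2}=3U_s$, and $I^+$ acts trivially on $U_s/U_{s+1}$.

\begin{lemma}\label{lem_slack}
Suppose that $k\ge1$, that $3^{k+\ord_3(n+j)}>n$, and that $u\equiv1\bmod3^k$. Let $(l,\tau)$ be $(l_0,\sigma)$ or $(l_1,\sigma^3)$. If $w\in W_{n,j}$ and $(\tau-1)w\in U_s(l)$, then $(\varphi_u-1)w\in U_{s+1}(l)+\Q_3y^n$.
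\end{lemma}

\begin{proof}
Give $3^ax^iy^{n-i}$ the weight $2a+n-i$ if $l=l_0$, and the weight $2a+i$ if $l=l_1$. Then $U_s(l)$ is spanned by the terms of weight at least $s$. We have $\tau=\exp\partial$, where $\partial=y\frac{d}{dx}$ in the first case and $\partial=3y\frac d{dx}$ in the second. In both cases $\partial^t/t!$ raises weights by at least $t$. Since $t\ge2\ord_3(t+1)$, the unipotent operator $\sum_{t\ge0}\partial^t/(t+1)!$ preserves $U_s(l)$, and so does its inverse. Its product with $\partial$ is $\tau-1$, so $\partial w\in U_s(l)$.

For $i\ge1$, the operator $\partial$ raises the weight of $x^iy^{n-i}$ by exactly $1+2\ord_3i$. The corresponding term of $w$ therefore has weight at least $s-1-2\ord_3i$. The operator $\varphi_u-1$ multiplies this term by $u^{n+j-i}-1$, which has valuation at least
\[ k+\min(\ord_3(n+j),\ord_3i)\ge1+\ord_3i. \]
The result has weight at least $s+1$.
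\end{proof}

\begin{proposition}\label{prop_induced}
If $k\ge1$ and $3^{k+\ord_3(n+j)}>n$, then $W=W_{n,j}^\sharp$ contains a $k$-balanced chain.
\end{proposition}

\begin{proof}
We pass from $U_0$ to $U_1$, and then to $U_2=3U_0$, by multiplying one monomial generator by $3$ at a time. All the intermediate lattices are $I$-stable. Let $U\supset U'$ be two consecutive ones. Then $U^\sharp/U'^\sharp$ is induced from a character of $I$ which is non-trivial on $-1$. Up to a twist by $\det$, it is therefore the space $\mathcal R$ of odd $\F_3$-valued functions on $\F_3x\oplus\F_3y$, the component of a function at $l$ being its restriction to $l$. The linear functions form a $2$-dimensional submodule $\mathcal S\subset\mathcal R$. Let $T^\circ$ be its preimage in $U^\sharp$. Our chain consists of all the steps $U^\sharp\supset T^\circ\supset U'^\sharp$.

We first show that these steps are balanced. There are isomorphisms
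\begin{align*}
W^\sigma&\cong\Q_3y^n\oplus\Q_3y^n,& w&\mapsto(w_{l_0},w_{l_1}),\\
W/(\sigma-1)W&\cong\Q_3\oplus\Q_3,& w&\mapsto\Big(\eta(w_{l_0}),\sum_{l\ne l_0}\eta(w_l)\Big).
\end{align*}
They identify $(U^\sharp)^\sigma$ with $(U\cap\Q_3y^n)\oplus(U(l_1)\cap\Q_3y^n)$, and $\overline{U^\sharp}$ with $\eta(U)\oplus\eta(U(l_1))$. If the monomial in which $U$ and $U'$ differ is neither $x^n$ nor $y^n$, then neither group changes. Otherwise each changes by index $3$, and we must check that the two changes occur at the same step.

If the monomial is $y^n$, then the image of $(U^\sharp)^\sigma$ in $\mathcal R$ is the line of functions supported on $l_0$, which is not contained in $\mathcal S$. The map $\mathcal R\to\overline{U^\sharp}/\overline{U'^\sharp}$ is $f\mapsto\pm\sum_{a\in\F_3}f(x+ay)$, which vanishes on $\mathcal S$. So both changes occur at $U^\sharp\supset T^\circ$. If the monomial is $x^n$, then the image of $(U^\sharp)^\sigma$ is the line of $\sigma$-invariant functions vanishing on $l_0$, which is contained in $\mathcal S$. The map is now $f\mapsto\pm f(y)$, which does not vanish on $\mathcal S$. So both changes occur at $T^\circ\supset U'^\sharp$.

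Now let $T$ be a member of the chain and let $u\equiv1\bmod3^k$. We can find $s$ and an $I$-stable lattice $U'$ with $U_{s+1}^\sharp\subset U'^\sharp\subset T\subset U_s^\sharp$, such that $T/U'^\sharp$ is $0$ or $\mathcal S$. In either case $1+\sigma+\sigma^2$ kills this quotient. Let $w\in\widehat T$ and put $w'=(\varphi_u-1)w$. Then $(\sigma^3-1)w\in U'^\sharp$. Consider the identity
\[ (\sigma-1)w'=(\varphi_u-1)(\sigma-1)w+\varphi_u\sigma(\sigma^{1/u-1}-1)w. \]
The first term on the right lies in $U_{s+1}^\sharp$, because $\varphi_u$ lies in every conjugate of $I^+$. The second lies in $U'^\sharp$, because $1/u-1\in3\Z_3$. Hence $(\sigma-1)w'\in U'^\sharp$.

Lemma \ref{lem_slack} applies to $w_{l_0}$ and $w_{l_1}$. It shows that, after subtracting an element of $W^\sigma$ from $w'$, we have $w'_l\in U'(l)$ for $l=l_0,l_1$. The relation $(\sigma-1)w'\in U'^\sharp$ then gives the same for the other two lines. So $(\varphi_u-1)w\in T+W^\sigma$, as required.
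\end{proof}

\subsection{Local conditions}

If $E$ is an elliptic curve and $T$ is a $\Gamma$-module, we write $T(E)$ for the Galois module obtained by twisting $T$ by the $\Gamma$-torsor of bases of $T_3E$. This agrees with the notation $W_{n,j}(E)$. If $M$ is as in (\ref{eq_simple}), then $M(E_b)$ is $E_b[3]$ or $E_{b^*}[3]$, according to the value of $e$.

\begin{proposition}\label{prop_local}
Let $j\notin\{1,-n\}$, let $T\supset T'$ be a step of a $k$-balanced chain in $W=W_{n,j}$ or $W^\sharp_{n,j}$, and let $M=T/T'$. Suppose that $\p$ is simple for $b\in\cO_\p^2$ and that $\Nm\p\equiv\pm1\bmod3^k$. Let $L_\p(b)$ be the image of $H^1(K_\p,T(E_b))$ in $H^1(K_\p,M(E_b))$. Then:
\begin{enumerate}
\item $\#L_\p(b)=\#H^0(K_\p,M(E_b))$.
\item If $b'\equiv b\bmod\p^2$, then every isomorphism $M(E_b)\to M(E_{b'})$ of Galois modules carries $L_\p(b)$ to $L_\p(b')$.
\end{enumerate}
\end{proposition}

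\begin{proof}
Let $q=\Nm\p$. The curve $E_b$ is the twist, by an unramified character of order at most $2$, of a Tate curve whose parameter is a uniformizer \cite[Ch.~V]{Sil}. So in a suitable basis of $T_3E_b$, the image of inertia is topologically generated by $\sigma$, and a lift of Frobenius acts as $\varphi=\pm\varphi_q$. We use this basis to drop $E_b$ from the notation.

The element $\varphi$ acts on $W_{n,j}^\sigma$ by $\pm q^{n+j}$, and on $(W_{n,j}/(\sigma-1)W_{n,j})(-1)$ by $\pm q^{j-1}$. Neither is a root of unity. By local duality and the Euler characteristic formula, $W_{n,j}$ has no cohomology over any finite extension of $K_\p$. The same then holds for $W$. It follows that $H^1(K_\p,T)\cong(\widehat T/T)^\varphi$. Now $\varphi-1$ is surjective on the subgroup $W^\sigma/T^\sigma$ of $\widehat T/T$, so
\[ \#H^1(K_\p,T)=|\det(\varphi-1\mid W^\sigma)|_3^{-1}\cdot\#\Phi(T)^\varphi . \]
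The same formula holds for $T'$. Write $\varphi=\varphi'\varphi_u$ with $\varphi'\in D$ and $u\equiv1\bmod3^k$. Then $\varphi_u$ acts trivially on $\Phi(T)$ and $\Phi(T')$, and Lemma \ref{lem_class} gives $\#H^1(K_\p,T)=\#H^1(K_\p,T')$. The first part follows from the exact sequence
\[ 0\to H^0(K_\p,M)\to H^1(K_\p,T')\to H^1(K_\p,T)\to L_\p(b)\to0 . \]

If $b'\equiv b\bmod\p^2$, then the two unramified characters agree, and the ratio of the two Tate parameters lies in the $3$-divisible group $1+\p\cO_\p$. So $T_3E_b\cong T_3E_{b'}$, and \emph{some} isomorphism $M(E_b)\to M(E_{b'})$ carries $L_\p(b)$ to $L_\p(b')$. It remains to show that each automorphism of the Galois module $M$ acts on $H^1(K_\p,M)$ as $\pm1$.

Such an automorphism commutes with $\sigma$, so it has the form $\pm(1+a(\sigma-1))$ with $a\in\F_3$. If $a\ne0$, then $\sigma$ commutes with $\varphi$ on $M$. This forces $q\equiv1\bmod3$, so $\varphi$ acts on $M$ as $\pm1$. If the sign is $-1$, then $H^1(K_\p,M)=0$. If it is $+1$, let $\xi$ be a cocycle. It factors through the tame Galois group, which has generators $\sigma,\varphi$ with $\varphi\sigma=\sigma^q\varphi$. As $1+\sigma+\sigma^2$ kills $M$, we have $\xi(\sigma^q)=\xi(\sigma)$, and the relation gives $(\sigma-1)\xi(\varphi)=0$. Hence the cocycle $(\sigma-1)\circ\xi$ is the coboundary of $\xi(\sigma)$.
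\end{proof}

\section{Ternary cubics, inner forms, and measures}\label{sec_orbits}

We now recall the description of $H^1(K,E_b[3])$ by orbits, and construct the local weight functions that we use to count them.

\subsection{Orbits and measures}

Let $V$ be the space of cubic forms in $x_1,x_2,x_3$, with the action $(gf)(x)=\det(g)^{-1}f(xg)$ of $G=\mathrm{PGL}_3$. For $b=(A,B)$, let
\[ w_b=x_2^2x_3-x_1^3-Ax_1x_3^2-Bx_3^3, \]
and let $Z_b\subset G$ be its stabilizer. The ring of invariants is generated by two forms, of degrees $4$ and $6$. We normalize them to give a map $\pi:V\to\A^2$, defined over $\Z[1/6]$, with $\pi(w_b)=b$. Then $\Delta\circ\pi$ is a multiple of the discriminant of a ternary cubic, which is absolutely irreducible. A diagonal matrix, depending only on $\lambda$, takes $\lambda w_{(A,B)}$ to $w_{(\lambda^4A,\lambda^6B)}$.

Let $F$ be a field of characteristic $0$, and let $b\in F^2$ satisfy $\Delta(b)\ne0$. We use the following standard facts (see \cite{BS}, \cite{Fis}). The fibre $\pi^{-1}(b)$ is a single geometric orbit. Translation on $E_b$ gives an isomorphism $E_b[3]\cong Z_b$. The $G(F)$-orbit of $w_b$ consists of the cubics in $\pi^{-1}(b)(F)$ that have an $F$-rational flex.

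A class $\alpha\in H^1(F,G)$, represented by a cocycle $\alpha_\tau$, defines a twisted pair $(G_\alpha,V_\alpha)$. The twisted Galois actions are $v\mapsto\alpha_\tau\tau(v)$ and $g\mapsto\alpha_\tau\tau(g)\alpha_\tau^{-1}$. The map $\pi$ descends to $V_\alpha$. By Galois descent \cite{BGW}, the $G_\alpha(F)$-orbits in $V_\alpha(F)$ with invariants $b$ correspond bijectively to the classes in $H^1(F,Z_b)$ that map to $\alpha$. The vector $gw_b$ corresponds to the cocycle $g^{-1}\alpha_\tau\tau(g)$, and its stabilizer is isomorphic to $Z_b$. Any identification between two twists is understood to be given by an element of $G(\overline F)$, so that it respects all of this structure.

Let $\omega_G$ and $\omega_V$ be generators over $\Z$ of the invariant top forms. They descend to every twist, and they define our measures at all places.

\begin{lemma}\label{lem_integral}
There are integers $N_0\ge1$ and $C_0\ge1$, with $6\mid N_0$, having the following properties:
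\begin{enumerate}
\item The map $\mu:G\times\A^2\to V$, $(g,b)\mapsto gw_b$, satisfies $\mu^*\omega_V=J\,\omega_G\wedge dA\wedge dB$ with $J\in\Z[1/N_0]^\times$. In particular it is \'etale over $\Z[1/N_0]$.
\item If $\p\nmid N_0$, $b\in\cO_\p^2$ and $\Delta(b)\ne0$, then the matrices by which the geometric points of $Z_b$ act on $V$, and by conjugation on $M_3$, become integral after multiplication by $\Delta(b)^{C_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By equivariance, the Jacobian $J$ is a polynomial in $b$. It is non-zero because $\mu$ is dominant. Scaling $V$ by $\lambda$ multiplies both $\omega_V$ and $dA\wedge dB$ by $\lambda^{10}$, so $J(\lambda^4A,\lambda^6B)=J(A,B)$, and $J$ is constant. The matrix entries in the second part are regular functions on the $3$-torsion of the universal curve, which is finite over $\Q[A,B,1/\Delta]$. After multiplication by a power of $\Delta$, they are integral over $\Z[1/N_0][A,B]$ for a suitable $N_0$.
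\end{proof}

Let $\theta(\p)$ be the measure of $\{v\in V(\cO_\p)\mid\ord_\p\Delta(\pi(v))=1\}$. The Lang--Weil estimate gives
\begin{equation}\label{eq_theta}
\theta(\p)=\Nm\p^{-1}+O(\Nm\p^{-3/2}).
\end{equation}
We fix a finite set $S_0$ of places of $K$, containing those that divide $N_0\infty$, such that $0<\theta(\p)\le\frac12$ for $\p\notin S_0$.

\subsection{Weight functions at simple primes}

If $\psi$ is a function on $V_\alpha(F)$, with $F$ a local field, its \emph{orbital integral} at $v$ is $\int_{G_\alpha(F)}\psi(g^{-1}v)\,dg$. In the next proposition the third property must hold exactly, while in the others we can afford any fixed power of $\Nm\p$.

\begin{proposition}\label{prop_weights}
Let $c=6C_0+2$. Let $\p\notin S_0$ be simple for $b_0\in\cO_\p^2$, and put $q=\Nm\p$, $Z=Z_{b_0}$ and $\cB=b_0+\p^c\cO_\p^2$. There are $K_\p$-isomorphisms $\iota_b:Z_b\to Z$, for $b\in\cB$, with the following property. For each $\xi\in H^1(K_\p,Z)$ there are an $\cO_\p$-lattice $\Lambda\subset V_\xi(K_\p)$ and a function $\psi\ge0$ on $V_\xi(K_\p)$ such that:
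\begin{enumerate}
\item $\pi(\Lambda)\subset\cO_\p^2$ and $\vol\Lambda\ge q^{-C}$.
\item $\psi$ is supported in $\Lambda$, is invariant under translation by $\p^c\Lambda$, and is bounded by $q^C$.
\item $\int\psi=q^{-2c}/\#Z(K_\p)$, and for each $b\in\cB$ the orbital integral of $\psi$ on the orbit corresponding to $\iota_b^{-1}\xi$ is $1$.
\item If $\xi$ has trivial image in $H^1(K_\p,G)$, then there is an identification of $V_\xi$ with $V$ over $K_\p$ under which $\Lambda\subset\p^{-C}V(\cO_\p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w=w_{b_0}$. We first construct a section of $\pi$ over $\cB$ whose values are fixed by $Z$. The projector $e=\frac19\sum_{\gamma\in Z(\overline K_\p)}\gamma$ on $V$ is defined over $K_\p$ and has entries in $\p^{-C_0}$. Since $Z$ fixes $w$ and preserves $\pi$, we have $d\pi_w\circ e=d\pi_w$. As $w_b$ is an affine function of $b$, it follows that
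\[ \pi\big(w+e(w_{b_0+t}-w)\big)=b_0+t+R(t), \]
where $R$ has terms of degrees $2$ to $6$, with coefficients in $\p^{-6C_0}$. The map $R$ is a contraction of $\p^c\cO_\p^2$, so $t\mapsto t+R(t)$ is an analytic automorphism of this set. Inverting it, we obtain an analytic section $s:\cB\to V(\cO_\p)$ of $\pi$ such that $s(b)$ is fixed by $Z$ and $s(b)\equiv w\equiv w_b\bmod\p^{c-C_0}$. By Lemma \ref{lem_integral} and Hensel's lemma, $s(b)=h(b)w_b$ with $h(b)\in G(\cO_\p)$ analytic in $b$ and congruent to $1$ modulo $\p^{c-C_0}$. The stabilizer of $s(b)$ has order $9$, so it equals $Z$. We let $\iota_b$ be conjugation by $h(b)$.

Choose a cocycle $\xi_\tau$ representing $\xi$. Then $s(b)\in V_\xi(K_\p)$, and its orbit corresponds to $\iota_b^{-1}\xi$. There is a Galois extension $K'/K_\p$, of degree dividing $9\cdot\#\mathrm{GL}_2(\F_3)$, which splits $Z$ and through which $\xi_\tau$ factors. It is tamely ramified, since $\p\nmid6$. Let $\cO'$ be its ring of integers, and put $\Lambda=V_\xi(K_\p)\cap V(\cO')$. Clearly $\pi(\Lambda)\subset\cO_\p^2$.

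Let $(a_i)$ be an $\cO_\p$-basis of $\cO'$. By tameness, the dual basis $(a_i^*)$ for the trace form lies in $\p^{-1}\cO'$. For $v\in V(\cO')$ we have
\[ v=\sum_ia_i^*\sum_{\tau\in\Gal(K'/K_\p)}\xi_\tau\tau(a_iv), \]
and each inner sum lies in $\p^{-C_0}\Lambda$. So $\cO'\Lambda\supset\p^{C_0+1}V(\cO')$, which proves the first property.

The same argument shows that the order $\mathcal M=(M_3)_\xi(K_\p)\cap M_3(\cO')$ satisfies $\cO'\mathcal M\supset\p^{C_0+1}M_3(\cO')$. In the situation of the fourth property, choose an isomorphism $(M_3)_\xi(K_\p)\cong M_3(K_\p)$ taking $\mathcal M$ into $M_3(\cO_\p)$. It is conjugation by some $g\in G(K')$, which identifies $V_\xi$ with $V$, and $gM_3(\cO')g^{-1}\subset\p^{-C_0-1}M_3(\cO')$. Each weight of $V$ is a sum of at most two roots, so the Cartan decomposition of $g$ gives $gV(\cO')\subset\p^{-2C_0-2}V(\cO')$. This proves the fourth property.

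Let $\cG_t$ be the kernel of $G(\cO')\to G(\cO'/\p^t\cO')$. It has no $3$-torsion for $t\geq1$, so it meets $Z$ trivially. Put
\[ \cG=\cG_1\cap G_\xi(K_\p),\qquad\Omega=\cG\cdot s(\cB)\subset\Lambda,\qquad\psi=\frac{\mathbf 1_\Omega}{\vol(\cG)\,\#Z(K_\p)}. \]
The map $\cG\times\cB\to\Omega$, $(g,b)\mapsto gh(b)w_b$, is bijective, and it preserves measures by Lemma \ref{lem_integral}. Also $gs(b)\in\Omega$ if and only if $g\in\cG Z(K_\p)$. These two facts give the third property.

Finally, let $v\in s(b)+\p^c\Lambda$. Then $b'=\pi(v)$ lies in $\cB$, and $v\equiv w_{b'}\bmod\p^{c-C_0}$. Hensel's lemma over $\cO'$ gives $v=gs(b')$ with $g\in\cG_{c-C_0}$. Each element $\xi_\tau\tau(g)\xi_\tau^{-1}$ also takes $s(b')$ to $v$, and it lies in $\cG_{c-2C_0}\subset\cG_1$. It must therefore equal $g$. So $g\in\cG$ and $v\in\Omega$. As $\cG$ preserves $\Lambda$, we conclude that $\Omega+\p^c\Lambda=\Omega$. It follows that $\psi\le\vol(\p^c\Lambda)^{-1}\int\psi\le q^C$, and this proves the second property.
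\end{proof}

\section{Counting Selmer classes}\label{sec_counting}

A \emph{system of local conditions} $L$ assigns a subgroup $L_\p(b)\subset H^1(K_\p,E_b[3])$ to each $\p\notin S_0$ and each $b\in\cO_\p^2$ for which $\p$ is simple, subject to two requirements:
\begin{itemize}
\item $\#L_\p(b)\le\#E_b[3](K_\p)$;
\item if $b'\equiv b\bmod\p^2$, then every $K_\p$-isomorphism $E_b[3]\to E_{b'}[3]$ carries $L_\p(b)$ to $L_\p(b')$.
\end{itemize}
For $b$ as in (\ref{eq_family}), let $S_b$ be the union of $S_0$ and the set of primes dividing $\Delta(b)$. Let $\Sel_L(b)\subset H^1(K,E_b[3])$ be the group of classes which are unramified outside $S_b$ and lie in $L_\p(b)$ at each simple prime $\p\notin S_0$. The aim of this section is the following theorem.

\begin{theorem}\label{thm_selmer}
For every system $L$ and every integer $r\ge1$, the quantity $\Avg(\dim_{\F_3}\Sel_L(b))^r$ is bounded by a constant depending only on $K$ and $r$.
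\end{theorem}

We first prove a version which involves only the small primes. Let $\m_y(b)$ be the product of the primes $\p\notin S_0$ with $\Nm\p\le y$ that are simple for $b$. Let $\Sel_{L,y}(b)\subset\Sel_L(b)$ be the subgroup of classes which are trivial at every place of $S_b$ not dividing $\m_y(b)$.

\begin{proposition}\label{prop_count}
There is a constant $\delta_0>0$, depending only on $K$, such that for $1\le y\le z$ and $2\le z\le X^{\delta_0}$ we have
\[ \sum_{\substack{b\in\cF(X)\\ \Nm\m_y(b)\le z}}\#\Sel_{L,y}(b)\ll X^{10d}. \]
\end{proposition}

The proof uses two estimates for lattice points.

\begin{lemma}\label{lem_lattice}
Let $Q\ge1$, and let $\Lambda\subset\R^{10d}$ be a lattice of covolume at most $Q$ whose non-zero vectors have length at least $1/Q$. Then each translate of $\Lambda$ has $\vol(\mathbf B)/\mathrm{covol}(\Lambda)+O(Q^CX^{10d-1})$ points in a ball $\mathbf B$ of radius $X\ge1$.
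\end{lemma}

\begin{proof}
By Minkowski's theorems, the covolume is $\gg Q^{-10d}$, and there is a fundamental parallelepiped of diameter $\ll Q^{10d}$. Now count the translates of this parallelepiped which meet the boundary of $\mathbf B$.
\end{proof}

For real $a_1,a_2\ge1$, let $t(a)=\mathrm{diag}(1,a_1,a_1a_2)\in G(K\otimes\R)$. We fix a Euclidean norm on $V(K\otimes\R)\cong\R^{10d}$. The next lemma is a form of the cusp estimate of \cite{BS}.

\begin{lemma}\label{lem_cusp}
For $Y\ge1$, the number of non-singular cubics $v\in V(\cO)$ which have no $K$-rational flex and satisfy $\|t(a)^{-1}v\|\le Y$ is $\ll Y^{10d}(a_1a_2)^{3d/2}$.
\end{lemma}

\begin{proof}
The element $t(a)$ multiplies the monomials by the following weights, whose product is $1$:
\[ \begin{array}{ccccc}
x_1^3&x_1^2x_2&x_1^2x_3&x_1x_2^2&x_2^3\\ \hline
a_1^{-2}a_2^{-1}&a_1^{-1}a_2^{-1}&a_1^{-1}&a_2^{-1}&a_1a_2^{-1}\\[8pt]
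x_1x_2x_3&x_2^2x_3&x_1x_3^2&x_2x_3^2&x_3^3\\ \hline
1&a_1&a_2&a_1a_2&a_1a_2^2
\end{array} \]
All conjugates of a coefficient of weight $\lambda$ are $O(\lambda Y)$. So this coefficient takes $O(\max(1,\lambda Y)^d)$ values, and it vanishes unless $\lambda Y\gg1$.

If the coefficients of $x_1^3,x_1^2x_2,x_1^2x_3$ vanish, then $[1:0:0]$ is a singular point. If those of $x_1^3,x_1^2x_2,x_1x_2^2$ vanish, then it is a singular point or a flex. We may therefore assume that $a_1,a_2\ll Y$. Then $\lambda Y\gg1$ for all but the first two weights, and the count is
\[ \ll\big(Y^{10}\max(1,a_1^2a_2/Y)\max(1,a_1a_2/Y)\big)^d . \]
To finish, note that $a_1^2a_2/Y\ll a_1a_2$ and $a_1a_2/Y\ll(a_1a_2)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_count}]
It is enough to count pairs $(b,\xi)$ with $\xi\in\Sel_{L,y}(b)$ non-zero. For each $\p\notin S_0$, fix representatives for the classes modulo $\p^c$ of those $b\in\cO_\p^2$ for which $\p$ is simple. A pair $(b,\xi)$ determines the ideal $\m=\m_y(b)$ and, for each $\p\mid\m$, a representative $b_\p\equiv b\bmod\p^c$ and a class $\xi_\p=\iota_b(\xi)\in L_\p(b_\p)$. We call $(\m,(b_\p,\xi_\p)_{\p\mid\m})$ the \emph{type} of the pair. There are $O(z^C)$ types.

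Fix a type which occurs, and let $\mathcal N$ be the number of pairs of that type. Let $\mathcal Q$ be the set of primes $\q\notin S_0$ with $\Nm\q\le y$ and $\q\nmid\m$. We will show that for every $H\ge1$,
\begin{equation}\label{eq_type}
\mathcal N\ll X^{10d}\prod_{\p\mid\m}\frac{\Nm\p^{-2c}}{\#Z_{b_\p}(K_\p)}\prod_{\q\in\mathcal Q}(1-\theta(\q))+z^CX^{10d}\big(H^CX^{-1}+H^{-1/3}\big).
\end{equation}

\emph{Step 1: passage to an integral.}
Let $(b,\xi)$ have the given type, and consider a place not dividing $\m$. If the place is in $S_b$, then $\xi$ is locally trivial there, and is represented by $w_b$. Otherwise it is a prime $\p$ at which $\xi$ is unramified. By Lemma \ref{lem_integral}, $\xi$ is then given by a cocycle with values in $G(\cO')$, for an unramified extension $\cO'$ of $\cO_\p$. This is a coboundary, by Lang's theorem and Hensel's lemma. So $\xi$ is represented by an element of $V(\cO_\p)$.

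In particular, the image $\alpha\in H^1(K,G)$ of $\xi$ is locally trivial away from $\m$. A central simple algebra over $K$ is determined by its localizations, so $\alpha$ depends only on the type. The pairs of this type therefore give $\mathcal N$ distinct $G_\alpha(K)$-orbits in $V_\alpha(K)$. Let $\mathcal V$ be their union.

At places not dividing $\m$ we identify $(G_\alpha,V_\alpha)$ with $(G,V)$, compatibly with a global integral model at almost all places. For a prime $\p\nmid\m$, let $\psi_\p$ be the characteristic function of $\Lambda_\p=V(\cO_\p)$. For $\p\mid\m$, we identify $V_\alpha$ with $V_{\xi_\p}$ and take $\Lambda_\p$ and $\psi_\p$ from Proposition \ref{prop_weights}. If $\alpha$ is trivial, we take $(G_\alpha,V_\alpha)=(G,V)$, with the identity identifications away from $\m$ and those of Proposition \ref{prop_weights}(4) at $\m$. Let $\psi_\infty$ be the characteristic function of the ball of radius $R_0X$ in $V(K\otimes\R)$, where $R_0$ is a large constant. Put $\Psi=\psi_\infty\prod_\p\psi_\p$.

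Let $v\in\mathcal V$ have invariants $b=(A,B)$. The orbital integral of $\psi_\p$ at $v$ is $1$ if $\p\mid\m$, and it is at least $\vol G(\cO_\p)=(1-\Nm\p^{-2})(1-\Nm\p^{-3})$ otherwise. Over $K\otimes\R$, the vector $v$ is conjugate to $Xw_{(A/X^4,B/X^6)}$, so the orbital integral of $\psi_\infty$ is $\gg1$. The stabilizer of $v$ has order at most $9$. Unfolding gives
\begin{equation}\label{eq_unfold}
\mathcal N\ll\int_{G_\alpha(K)\backslash G_\alpha(\A_K)}\ \sum_{v\in\mathcal V}\Psi(g^{-1}v)\,dg .
\end{equation}
Every inner form of $\mathrm{PGL}_3$ has Tamagawa number $3$ \cite[Ch.~III]{Wei}, so the volume of the domain of integration depends only on $K$.

\emph{Step 2: short vectors.}
For $g\in G_\alpha(\A_K)$, let
\[ \Lambda_g=\{g_\infty^{-1}v\mid v\in V_\alpha(K),\ g_\p^{-1}v\in\Lambda_\p\text{ for all }\p\}. \]
This is a lattice in $V(K\otimes\R)$. Its covolume is a fixed multiple of $\prod_{\p\mid\m}\vol(\Lambda_\p)^{-1}$, so it is $\ll z^C$.

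Suppose that $\alpha$ is non-trivial. Then it is the class of a division algebra, and $G_\alpha$ has no non-trivial cocharacter over $K$. By Kempf's form of the Hilbert--Mumford criterion \cite[\S4]{Kem}, an unstable $K$-rational vector is contracted to $0$ by a cocharacter defined over $K$. Hence $\pi(v)\ne0$ for every non-zero $v\in V_\alpha(K)$. The invariants of the elements of $\Lambda_g$ lie in a fixed fractional ideal. So the non-zero vectors of $\Lambda_g$ have length $\gg1$, uniformly in $\alpha$ and $g$.

Suppose instead that $\alpha$ is trivial. By reduction theory \cite[\S I.2.1]{MoW}, $G(K)\backslash G(\A_K)$ is covered by a Siegel set whose elements have the form $g=t(a)g'$, with $a_1,a_2\ge1$ and $g'$ in a fixed compact set. The push-forward of Haar measure from this Siegel set to the variable $a$ is $\ll(a_1a_2)^{-2d}\,d^\times a_1\,d^\times a_2$. There is a positive integer $N_1\ll z^C$ such that $N_1g_\infty\Lambda_g\subset V(\cO)$ for all such $g$. The elements of $\mathcal V$ are non-singular and have no rational flex, and $\Psi\ll z^C$. By Lemma \ref{lem_cusp}, with $Y\ll N_1X$, the region $a_1a_2>H$ contributes to (\ref{eq_unfold}) an amount
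\[ \ll z^CX^{10d}\int_{\substack{a_1,a_2\ge1\\ a_1a_2>H}}(a_1a_2)^{-d/2}\,d^\times a_1\,d^\times a_2\ll z^CX^{10d}H^{-1/3}. \]
In the remaining region, the non-zero vectors of $\Lambda_g$ have length $\gg N_1^{-1}H^{-2}$.

In either case, it now suffices to bound the integrand in (\ref{eq_unfold}) when the non-zero vectors of $\Lambda_g$ have length $\gg z^{-C}H^{-2}$.

\emph{Step 3: the sieve.}
Fix such a $g$. Let $\fd$ be a squarefree product of primes of $\mathcal Q$. Let $\Sigma(\fd)$ be the sum of $\Psi(g^{-1}v)$ over those $v\in V_\alpha(K)$ with $\ord_\q\Delta(\pi(v))=1$ for all $\q\mid\fd$. This is a sum over the points of $\Lambda_g$ in a ball, with a weight which is $\ll z^C$ and is constant on the cosets of a sublattice of index $\Nm(\m^c\fd^2)^{10}$. Applying Lemma \ref{lem_lattice} to each coset, we find that
\[ \Sigma(\fd)=\theta(\fd)\mathcal X+O\big((zH\,\Nm\fd)^CX^{10d-1}\big),\qquad\mathcal X=\kappa X^{10d}\prod_{\p\mid\m}\int\psi_\p . \]
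Here $\theta(\fd)=\prod_{\q\mid\fd}\theta(\q)$, and $\kappa$ is a constant.

If $v\in\mathcal V$, then no prime of $\mathcal Q$ is simple for $\pi(v)$. Selberg's sieve \cite[Ch.~7]{FI} therefore gives, for any $R\geq1$,
\[ \sum_{v\in\mathcal V}\Psi(g^{-1}v)\le\mathcal X\Big(\sum_{\Nm\fd\le R}\ \prod_{\q\mid\fd}\frac{\theta(\q)}{1-\theta(\q)}\Big)^{-1}+O\big((zHR)^CX^{10d-1}\big). \]
Form a random $\fd$ by including each $\q\in\mathcal Q$ independently with probability $\theta(\q)$. The sum in parentheses equals $\prod_{\q\in\mathcal Q}(1-\theta(\q))^{-1}$ times the probability that $\Nm\fd\le R$. By (\ref{eq_theta}), the expectation of $\log\Nm\fd$ is at most $C_1\log z$ for a constant $C_1$. We take $R=z^{2C_1}$, so that the probability is at least $\frac12$. Together with Proposition \ref{prop_weights}(3), this proves (\ref{eq_type}).

\emph{Step 4: summation over types.}
The set of $b\in\cO_\p^2$ with $\p\mid\Delta(b)$ has measure $\Nm\p^{-1}$. Since $\#L_\p(b_\p)\le\#Z_{b_\p}(K_\p)$, we have
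\[ \sum_{b_\p}\ \sum_{\xi_\p\in L_\p(b_\p)}\frac{\Nm\p^{-2c}}{\#Z_{b_\p}(K_\p)}\le\frac1{\Nm\p}. \]
The sum over all types of the first term in (\ref{eq_type}) is therefore at most
\[ X^{10d}\prod_{\p\notin S_0,\ \Nm\p\le y}\big(1-\theta(\p)+\Nm\p^{-1}\big), \]
which is $\ll X^{10d}$ by (\ref{eq_theta}). The sum of the second terms is $\ll z^CX^{10d}(H^CX^{-1}+H^{-1/3})$. This is also $\ll X^{10d}$, if we take $H$ to be a large fixed power of $z$ and then take $\delta_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_selmer}]
In this proof, implied constants may also depend on $r$. Let $\delta=\min(\delta_0,1/(2r+2))$ and $z=X^\delta$, and put $y_i=z^{2^{-i}}$ for $i\ge0$. We write $\mathbf E$ and $\mathbf P$ for the mean and the proportion over $\cF(X)$. Let $i(b)$ be the least $i$ such that $\Nm\m_{y_i}(b)\le z$. Let $s(b)=\dim\Sel_{L,y_{i(b)}}(b)$, and let $\nu(b)$ be the number of primes $\p\notin S_0$ with $\Nm\p\le z$ and $\p^2\mid\Delta(b)$.

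Since $|\Nm\Delta(b)|\ll X^{12d}$, at most $O(2^i)$ primes of norm greater than $y_i$ divide $\Delta(b)$. The local cohomology groups of $E_b[3]$ have dimension $O(1)$ at every place. Hence
\[ \dim\Sel_L(b)\le s(b)+O\big(2^{i(b)}+\nu(b)\big). \]
We bound the $r$th moment of each term.

If $\Nm\mathfrak a\le X$, then each residue class modulo $\mathfrak a$ contains a proportion $\ll\Nm\mathfrak a^{-2}$ of $\cF(X)$. For $\p\nmid6$, the conditions $\p\mid\Delta$ and $\p^2\mid\Delta$ have densities $\Nm\p^{-1}$ and at most $2\Nm\p^{-2}$. Expanding the powers as sums over tuples of primes, and using $\sum_{\Nm\p\le y}(\log\Nm\p)^t/\Nm\p\ll(\log y)^t$ for $t\ge1$, we obtain
\[ \mathbf E\,\nu(b)^r\ll1,\qquad\mathbf E\,(\log\Nm\m_{y_i}(b))^{r+1}\ll(\log y_i)^{r+1}. \]
Markov's inequality gives $\mathbf P(i(b)>i)\le\mathbf P(\Nm\m_{y_i}(b)>z)\ll2^{-i(r+1)}$. Therefore $\mathbf E\,2^{ri(b)}\ll1$. Finally,
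\[ s(b)^r\ll i(b)^r+3^{s(b)-i(b)}\le i(b)^r+\sum_{\substack{i\ge0\\ \Nm\m_{y_i}(b)\le z}}3^{-i}\,\#\Sel_{L,y_i}(b), \]
and the last sum has mean $O(1)$ by Proposition \ref{prop_count}.
\end{proof}

\section{Applications to symmetric powers}

It remains to apply Theorem \ref{thm_selmer} to the steps of a balanced chain.

\subsection{Selmer groups}

\begin{proof}[Proof of Theorem \ref{thm_main}]
In the first case, put $k=1$ and $W=W_{n,j}$. In the second, put $W=W_{n,j}^\sharp$. By Proposition \ref{prop_small} or Proposition \ref{prop_induced}, $W$ contains a $k$-balanced chain $T_0\supset\dots\supset T_m=3T_0$, with $m\le2(n+1)$. Put $M_i=T_i/T_{i+1}$. Since $K$ contains $\cos(2\pi/3^k)$, every prime $\p\nmid3$ satisfies $\Nm\p\equiv\pm1\bmod3^k$.

By (\ref{eq_simple}), we have $M_i(E_b)\cong E_{b_i}[3]$, where $b_i$ is $b$ or $b^*$ according to the value of $i$. For $\p\notin S_0$, the map $b\mapsto b^*$ is a linear automorphism of $\cO_\p^2$ which preserves $\ord_\p\Delta$. Proposition \ref{prop_local} therefore shows that the images of the groups $H^1(K_\p,T_i(E_b))$ in $H^1(K_\p,E_{b_i}[3])$ form a system of local conditions $L_i$.

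Let $\Pi$ be the Galois group of the maximal extension of $K$ unramified outside $S_b$, and let $H_i=H^1(\Pi,T_i(E_b))$. These are finitely generated $\Z_3$-modules. The cokernel of $H_{i+1}\to H_i$ embeds in $H^1(\Pi,M_i(E_b))$, and its image lies in $\Sel_{L_i}(b_i)$. The image of $H_m$ in $H_0$ is $3H_0$. Since $W_{n,j}$ is a direct summand of $W$, and $G_{K,b}$ is a quotient of $\Pi$, we find that
\[ \dim_{\Q_3}H^1(G_{K,b},W_{n,j}(E_b))\le\dim_{\F_3}H_0/3H_0\le\sum_{i=0}^{m-1}\dim_{\F_3}\Sel_{L_i}(b_i). \]
The map $b\mapsto b^*$ embeds $\cF(X)$ in $\cF(\sqrt3X)$. By Theorem \ref{thm_selmer}, each summand thus has $r$th moment bounded in terms of $K$ and $r$. The theorem follows from Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_selmer}]
Take $j=(1-n)/2$, so that $j\notin\{1,-n\}$ and $n+j=(n+1)/2$. If $n=2\cdot3^s-1$, then $3^{1+\ord_3(n+j)}=3^{s+1}>n$, so the second condition of Theorem \ref{thm_main} holds with $k=1$. The other cases satisfy the hypotheses of that theorem directly.
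\end{proof}

\subsection{Algebraic cycles}

\begin{proof}[Proof of Corollary \ref{cor_cycles}]
By the K\"unneth and Clebsch--Gordan formulae, $H^{2i-1}_{\text{\'et}}(E_{b,\overline K}^N,\Q_3(i))$ is a direct sum of representations $W_n(E_b)$ with $n\le N$ odd. The multiplicities do not depend on $b$. If $\p\nmid6\Delta(b)$, then $W_n(E_b)$ is unramified at $\p$ and pure of weight $-1$, so $H^1(K_\p,W_n(E_b))=0$. Hence $H^1(K,W_n(E_b))=H^1(G_{K,b},W_n(E_b))$, and Theorem \ref{thm_main} applies to each summand.
\end{proof}

\begin{thebibliography}{BSW26}

\bibitem[BGW15]{BGW} M. Bhargava, B. H. Gross and X. Wang, Arithmetic invariant theory II: pure inner forms and obstructions to the existence of orbits, in \emph{Representations of reductive groups}, Progr. Math. 312, Birkh\"auser, 2015.

\bibitem[BK90]{BK} S. Bloch and K. Kato, $L$-functions and Tamagawa numbers of motives, in \emph{The Grothendieck Festschrift}, Vol. I, Progr. Math. 86, Birkh\"auser, 1990.

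\bibitem[BS15]{BS} M. Bhargava and A. Shankar, Ternary cubic forms having bounded invariants, and the existence of a positive proportion of elliptic curves having rank 0, \emph{Ann. of Math.} 181 (2015), 587--621.

\bibitem[BST97]{BST} J. Buhler, C. Schoen and J. Top, Cycles, $L$-functions and triple products of elliptic curves, \emph{J. Reine Angew. Math.} 492 (1997), 93--133.

\bibitem[BSW26]{BSW} M. Bhargava, A. Shankar and X. Wang, Geometry-of-numbers methods over global fields II: coregular representations, arXiv:2604.16978.

\bibitem[DW09]{DW} N. Dummigan and M. Watkins, Critical values of symmetric power $L$-functions, \emph{Pure Appl. Math. Q.} 5 (2009), 127--161.

\bibitem[Erd52]{Erd} P. Erd\H{o}s, On the sum $\sum_{k=1}^xd(f(k))$, \emph{J. London Math. Soc.} 27 (1952), 7--15.

\bibitem[FI10]{FI} J. Friedlander and H. Iwaniec, \emph{Opera de cribro}, Amer. Math. Soc. Colloq. Publ. 57, 2010.

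\bibitem[Fis06]{Fis} T. Fisher, Testing equivalence of ternary cubics, in \emph{Algorithmic number theory}, Lecture Notes in Comput. Sci. 4076, Springer, 2006.

\bibitem[Kem78]{Kem} G. Kempf, Instability in invariant theory, \emph{Ann. of Math.} 108 (1978), 299--316.

\bibitem[KPS24]{KPS} P. Koymans, C. Pagano and E. Sofos, Elliptic fibrations and $3\cdot2^k$, arXiv:2409.02080.

\bibitem[KS26]{KS} P. Koymans and A. Smith, Tamagawa ratios and unbounded Selmer moments, arXiv:2606.31649.

\bibitem[MW95]{MoW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

\bibitem[MW06]{MW} P. Martin and M. Watkins, Symmetric powers of elliptic curve $L$-functions, arXiv:math/0604095.

\bibitem[Poo12]{Poo} B. Poonen, Average rank of elliptic curves, S\'eminaire Bourbaki, arXiv:1203.0809.

\bibitem[Sil94]{Sil} J. H. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Grad. Texts in Math. 151, Springer, 1994.

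\bibitem[Wei82]{Wei} A. Weil, \emph{Adeles and algebraic groups}, Progr. Math. 23, Birkh\"auser, 1982.

\end{thebibliography}
\end{document}
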